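\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\renewcommand{\k}{\mathbf{k}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
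\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Rdim}{Rdim}
\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\gdim}{gdim}
\DeclareMathOperator{\mdim}{mdim}

\title[A Whitney embedding theorem for noncommutative varieties]
{A Whitney embedding theorem for noncommutative varieties and partially
wrapped Fukaya categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a universal constant factor, the least dimension of a smooth
projective variety whose derived category contains a given smooth and proper
DG-category. It is the sum of the diagonal dimension of the category and the
least dimension of a variety carrying its noncommutative motive. We also
characterize the Rouquier dimension and the diagonal dimension by means of
faithful and separable functors. As an application, the partially wrapped Fukaya
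category of any graded surface is a quotient of the derived category of a smooth
projective variety of dimension at most $30$. For polarized Weinstein manifolds
the same holds with a bound that is linear in their dimension.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\cT$ be a smooth and proper DG-category. Two numbers measure its dimension
from the inside (see \cite{Ro}, \cite{BF}, \cite{EL}):
\begin{align*}
&\Rdim\cT: \text{ the number of cones needed to build every object from a single one,}\\
&\Ddim\cT: \text{ the number of cones needed to build the diagonal from external products.}
\end{align*}
Both are finite, and $\Rdim\cT\le\Ddim\cT$. Two further numbers compare $\cT$
with smooth projective varieties:
\begin{align*}
&\gdim\cT: \text{ the least $\dim X$ such that $\cT$ embeds fully faithfully into $D^b(X)$,}\\
&\mdim\cT: \text{ the least $\dim Y$ such that the motive of $\cT$ is a summand of that of $D^b(Y)$.}
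\end{align*}
The last condition refers to integral noncommutative Chow motives. It means that
some composition $\cT\to D^b(Y)\to\cT$ has the same class as the identity in
$K_0(\Fun(\cT,\cT))$. We allow $Y$ to be disconnected, and a minimum over the
empty set is $\infty$. For instance, $\mdim\cT=0$ if $\cT$ is an admissible
subcategory of a category with a full exceptional collection.

Mirror symmetry gives a reason to study $\gdim$. Lekili and Polishchuk \cite{LP}
found commutative mirrors, namely nodal stacky curves, for punctured surfaces of
every genus with suitable gradings. Once stops are added to make the Fukaya
category proper, their mirror becomes noncommutative: it is an Auslander order
over the curve. These categories have full exceptional collections, so by a
theorem of Orlov \cite{O2} they embed into derived categories of smooth
projective varieties. But Orlov's variety is a tower of projective bundles with
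a new storey for each object of the collection. Its dimension therefore grows
with the genus, although the categories in question behave like curves. One
would like an analogue of Whitney's theorem, in which the dimension of the
ambient space depends linearly on the intrinsic dimension and on nothing else.

Embeddings of small dimension have been constructed in particular cases.
Kuznetsov \cite{Ku} embedded Bondal's quiver with relations, which describes the
Auslander order of a nodal cubic, into a threefold. Further constructions for
quiver algebras are in \cite{O3}, and Belmans and Raedschelders \cite{BR} found
both examples of and obstructions to embeddings into surfaces. In general, the
inequality $\Ddim D^b(X)\le 2\dim X$ shows that $\gdim\cT$ is at least
$\frac12\Ddim\cT$, and it is clearly at least $\mdim\cT$. Our main result says
that, up to a constant factor, there are no other obstructions.

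\medskip\noindent
{\bf Theorem A.} {\it For every nonzero smooth and proper DG-category $\cT$,
\[
\tfrac13\,(\Ddim\cT+\mdim\cT)\ \le\ \gdim\cT\ \le\ 10^5\,(\Ddim\cT+\mdim\cT+1).
\]
If $\mdim\cT=0$, then $\gdim\cT\le 882\,(\Ddim\cT+1)$. The varieties giving
these upper bounds can be chosen to be rational.}
\medskip

The bound does not involve the rank of $K_0(\cT)$, the dimensions of the
morphism spaces, or the range of degrees in which they live. It applies, for
example, to finite-dimensional algebras of global dimension $d$, for which
$\Ddim\le d$ and $\mdim=0$. We have not tried to optimize the constants, and
they are surely far from sharp.

If one asks for less than full faithfulness, the motive plays no role. Call a
functor \emph{separable} if the counit of the adjunction with its left adjoint
has a section. Separable functors are faithful.

\medskip\noindent
{\bf Theorem B.} {\it Let $\cT$ be a nonzero smooth and proper DG-category. Then
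$\Rdim\cT+1$ (resp., $\Ddim\cT+1$) is the least $\ell$ for which $\cT$ admits a
faithful (resp., separable) functor to a proper DG-category with a full
exceptional collection of length $\ell$. The least dimension of a smooth
projective variety $X$ with a faithful (resp., separable) functor
$\cT\to D^b(X)$ lies between $\frac12\Rdim\cT$ and $12\Rdim\cT$ (resp., between
$\frac12\Ddim\cT$ and $12\Ddim\cT$).}
\medskip

On the A-side we obtain the following. All Fukaya categories are
$\mathbb{Z}$-graded and split-closed, and quotients are Verdier quotients
followed by split closure.

\medskip\noindent
{\bf Theorem C.} {\it (i) Let $\cW$ be the partially wrapped Fukaya category of
a connected graded surface with nonempty boundary, with any genus, any line
field and any finite set of stops. Then $\cW$ is a quotient of $D^b(X)$ for a
smooth projective rational variety $X$ of dimension at most $30$.

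\noindent
(ii) Let $\cW$ be the wrapped Fukaya category of a polarized Weinstein manifold
of real dimension $2n$. Then the same holds with $\dim X\le 28n+16$.

In both cases, if $\cW$ is proper, then it is an admissible subcategory of
$D^b(X)$.}
\medskip

Unlike the theorems of \cite{LP}, this does not give an equivalence with the
whole of $D^b(X)$. In exchange, it holds for all gradings of a surface and in
all dimensions, and the B-side is a smooth projective variety.

The proof of Theorem A has three parts. First, we show that an exceptional
object can be added to an embedded exceptional collection at the cost of $12$
dimensions. For this we cut the fibres of the projective bundles of \cite{O2}
down to rational surfaces, and we use an auxiliary $8$-fold to absorb gluing
bimodules of arbitrarily large cohomological amplitude. Second, we approximate
$\cT$ by an exceptional collection of length $\Ddim\cT+1$, which yields a
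separable functor. Third, we turn a separable functor to $\cS$ into an embedding
into a category glued from at most $63$ copies of $\cS$. This last step is a
relative and quantitative version of Efimov's theorem \cite{Ef} on the Wall
finiteness obstruction for DG-categories. The idea that the class of the
diagonal is the only obstruction is his, and we use the mapping torus trick of
Mather \cite{Ma} from the classical theory. What we add is a bound on the number
of steps that does not depend on the categories.

Sections \ref{geom-sec}, \ref{tower-sec} and \ref{cell-sec} carry out these three
parts. Theorem B is proved at the end of Section \ref{tower-sec}, and Theorem A
at the end of Section \ref{cell-sec}. Section \ref{Fuk-sec} deduces Theorem C
from the results of Section \ref{geom-sec}.

\medskip\noindent
{\it Conventions.} The field $\k$ is algebraically closed, of any
characteristic. A \emph{category} is a small, pretriangulated, split-closed
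$\k$-linear DG-category. Functors, colimits and universal properties are
understood in the $\infty$-category of these, and $\Hom$ denotes the complex of
morphisms. We write \emph{saturated} for smooth and proper. If $\cS$ is
saturated, then $\Fun(\cS,\cB)\simeq\cS^{op}\ot\cB$, and every functor between
saturated categories has both adjoints (see \cite{TV}). In a semiorthogonal
decomposition $\lan\cA,\cB\ran$ there are no morphisms from $\cB$ to $\cA$. Such
a category is determined by $\cA$, $\cB$ and the bimodule $\Hom(\cA,\cB)$. It is
saturated if and only if $\cA$ and $\cB$ are saturated and the bimodule is
perfect (see \cite{KL}, \cite{O2}).

\section{Gluing with control of the dimension}\label{geom-sec}

Call a connected smooth projective variety $X$ a \emph{host} if it is rational
and $H^*(X,\cO_X)=\k$. A product of hosts is a host. An object of $D^b(X)$ is
\emph{locally split} if Zariski locally it is a direct sum of shifts of $\cO_X$.
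A subcategory is locally split if all its objects are.

\subsection{Complexes as direct images of line bundles}

The next lemma combines two familiar ideas. Complexes are direct images of vector
bundles on products with projective spaces (cf.\ \cite{EES}), and vector bundles
are direct images of line bundles (cf.\ \cite{Sch}).

\begin{lem}\label{line-lem}
Let $B$ be a host and let $\cE$ be a complex of vector bundles on $B$ in degrees
$0,\ldots,a$, where $a\ge1$. There are a host $W$ of dimension $\dim B+a+3$, a
morphism $\rho:W\to B$ and a line bundle $\cL$ on $W$ such that
\[
R\rho_*\cO_W\simeq\cO_B,\qquad R\rho_*\cL^{-1}=0,\qquad R\rho_*\cL\simeq\cE[-1].
\]
Moreover, every morphism $\rho^*M\to\rho^*N\ot\cL$, with $M,N\in D^b(B)$, is
Zariski locally zero.
\end{lem}

\begin{proof}
Pull $\cE=[\cE^0\to\cdots\to\cE^a]$ back to $B\times\P^1$. Add the summand
$\cE^a\boxtimes\cO(-1)^{2}$ in degree $a-1$, and map it onto
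$\cE^a\boxtimes\cO$ by the Euler surjection. This does not change the direct
image on $B$. The last differential is now surjective, so the new complex is
quasi-isomorphic to a complex of vector bundles in degrees $0,\ldots,a-1$. After
$a$ such steps we get a vector bundle $\cV$ on $B_1=B\times(\P^1)^a$ whose
derived direct image is $\cE$. Adding two copies of $\cO(-1,0,\ldots,0)$, we may
assume that its rank $r$ is at least $2$.

Let $\pi:\P(\cV)\to B_1$ be the projective bundle with $\pi_*\cO(1)=\cV$, and
choose a line bundle $A$ on $B_1$ such that $\cO(1)\ot\pi^*A$ is very ample. Let
$W'\subset\P(\cV)\times\P^1$ be the zero locus of $r-2$ general sections of
$(\cO(1)\ot\pi^*A)\boxtimes\cO_{\P^1}(1)$. By Bertini's theorem, $W'$ is smooth
of dimension $\dim B_1+2$. Let $\cL'$ be the restriction of
$\cO(1)\boxtimes\cO_{\P^1}$ to $W'$. The terms of the Koszul resolution of
$(\cL')^{m}$ are direct sums of copies of
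\[
(\cO(m-j)\ot\pi^*A^{-j})\boxtimes\cO_{\P^1}(-j),\qquad 0\le j\le r-2.
\]
Such a term has zero derived direct image on $B_1$ if $j=1$ or if
$1-r\le m-j\le-1$. For $m=-1$ this covers all the terms, and for $m=0,1$ it
covers all those with $j>0$. So the derived direct images of $(\cL')^{-1}$,
$\cO_{W'}$ and $\cL'$ on $B_1$ are $0$, $\cO$ and $\cV$. In particular
$H^*(W',\cO)=\k$, and $W'$ is connected. The fibres of $W'\to B_1\times\P^1$ are
nonempty linear subspaces, so the generic fibre is a line. Hence $W'$ is
rational.

Finally, put $W=W'\times\P^1$ and $\cL=\cL'\boxtimes\cO(-2)$. The three formulas
follow. By the K\"unneth formula, a morphism $\rho^*M\to\rho^*N\ot\cL$ is the
product of a morphism on $W'$ with the generator of $H^1(\P^1,\cO(-2))$. It
therefore vanishes on $W'\times U$ for every affine open $U\subset\P^1$.
\end{proof}

Let $X$ and $Y$ be hosts, and let $\cA\subset D^b(X)$ and $\cB\subset D^b(Y)$ be
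admissible. For $\cE\in D^b(X\times Y)$ we denote by $\lan\cA,\cB\ran_\cE$ the
category glued along the bimodule
\[
\Hom(M,N)=R\Gamma(X\times Y,(M^\vee\boxtimes N)\ot\cE),\qquad M\in\cA,\ N\in\cB.
\]
Every perfect bimodule has this form, since
$\cA\ot\cB^{op}$ is a full subcategory of $D^b(X\times Y)$.

\begin{cor}\label{short-cor}
Suppose that $\cE$ is a complex of vector bundles in $a+1$ consecutive degrees,
where $a\ge1$. Then $\lan\cA,\cB\ran_\cE$ embeds into $D^b(W)$ for a host $W$ of
dimension $\dim X+\dim Y+a+3$. If $\cA$ and $\cB$ are locally split, so is the
image.
\end{cor}

\begin{proof}
Shifting $\cE$ does not change the glued category, so assume that the degrees
are $0,\ldots,a$. Apply Lemma \ref{line-lem} to $B=X\times Y$, and consider the
functors
\begin{equation}\label{emb-eq}
M\mapsto\rho^*(M\boxtimes\cO_Y),\qquad N\mapsto\rho^*(\cO_X\boxtimes N)\ot\cL[1].
\end{equation}
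They are fully faithful, because $R\rho_*\cO=\cO$ and $X$ and $Y$ are hosts.
Their images are semiorthogonal, because $R\rho_*\cL^{-1}=0$. The projection
formula identifies the bimodule between them with the one given by
$R\rho_*\cL[1]=\cE$. Every object of the subcategory they generate is the cone
of a morphism from the first image to the second. This morphism is locally zero,
which proves the last claim.
\end{proof}

\subsection{Complexes of large amplitude}

The dependence on $a$ in Corollary \ref{short-cor} has to be removed. We do this
with an exceptional object of large amplitude on a variety of fixed dimension.

If $E_0,\ldots,E_N$ are the exceptional curves on the blow-up of $\P^2$ at $N+1$
distinct points, then the line bundles $y_j=\cO(E_j)$ are exceptional and
mutually orthogonal. Indeed, for $i\ne j$ the cohomology of $\cO(E_i-E_j)$ is
that of the ideal sheaf of a point in $\P^2$. Any set of the $y_j$ generates a
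locally split subcategory.

\begin{lem}\label{zigzag-lem}
For every $N\ge1$ there are a host $Z$ of dimension $8$, line bundles
$u_1,\ldots,u_N$ and $v_0,\ldots,v_N$ on $Z$, a locally split exceptional object
$x\in D^b(Z)$, and morphisms
\[
V_0\xleftarrow{\beta_1}U_1\xrightarrow{\alpha_1}V_1\xleftarrow{\beta_2}\cdots
\xleftarrow{\beta_N}U_N\xrightarrow{\alpha_N}V_N,
\qquad U_j=u_j[j],\quad V_j=v_j[j+2],
\]
such that $R\Gamma(Z,-\ot x)$ takes every object of this diagram to $\k$ and
every arrow to the identity.
\end{lem}

\begin{proof}
Apply Corollary \ref{short-cor} to two copies of the above surface, with
$\cA=\lan y_1,\ldots,y_N\ran$, $\cB=\lan y_0,\ldots,y_N\ran$, $a=1$ and
\[
\cE=\bigoplus_{j=1}^N\Bigl((y_j\boxtimes y_{j-1}^{-1})\oplus(y_j\boxtimes y_j^{-1})[-1]\Bigr).
\]
We get a host $Z$ of dimension $2+2+1+3=8$. Let $u_j$ and $v_j[1]$ be the images
of $y_j$ under the two functors \eqref{emb-eq}. Then
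$\Hom(U_j,V_{j-1})=\Hom(U_j,V_j)=\k$, and there are no other morphisms, in any
degree, between distinct objects among the $U_j$ and $V_j$. Thus these objects
generate a locally split subcategory equivalent to the derived category of a
quiver of type $A_{2N+1}$. The representation with $\k$ at every vertex and the
identity on every arrow is exceptional. It has the form $\Hom(x^\vee,-)$ for an
exceptional object $x^\vee$ of the subcategory, and we let $x$ be the dual
complex.
\end{proof}

\begin{prop}\label{glue-prop}
For every $\cE\in D^b(X\times Y)$, the category $\lan\cA,\cB\ran_\cE$ embeds
into $D^b(W)$ for a host $W$ with
\[
\dim W\le 2(\dim X+\dim Y)+12.
\]
If $\cE$ is locally split, one can take $\dim W=\dim X+\dim Y+12$. If in
addition $\cA$ and $\cB$ are locally split, so is the image.
\end{prop}

\begin{proof}
After a shift, $\cE$ is a complex of vector bundles in degrees $1,\ldots,N$. Let
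$K^j\subset\cE^j$ be the kernel of the differential. The stalks of all the $K^j$
have projective dimension at most $t=\dim X+\dim Y$. If $\cE$ is locally split,
we can take $t=0$ instead. Indeed, over a local ring such a complex is the direct
sum of a contractible complex and a complex of free modules with zero
differential.

Consider the subcomplexes
\[
C_j=K^j[-j],\qquad D_j=[\cE^j\to K^{j+1}]
\]
of $\cE$, where $D_j$ lies in degrees $j$ and $j+1$. We have inclusions
$\iota_j:C_j\to D_j$ and $\iota'_j:C_j\to D_{j-1}$, and an exact sequence of
complexes
\begin{equation}\label{zigzag-eq}
0\to\bigoplus_{j=1}^N C_j\xrightarrow{\ \iota-\iota'\ }\bigoplus_{j=0}^N D_j\to\cE\to0.
\end{equation}
(In degree $j$ it reads $0\to K^j\to\cE^j\oplus K^j\to\cE^j\to0$.) With $Z$ as
in Lemma \ref{zigzag-lem}, define an object of $D^b(X\times Y\times Z)$ by
\[
\cF=\Cone\Bigl(\bigoplus_j C_j\boxtimes U_j
\xrightarrow{\ \iota\boxtimes\alpha-\iota'\boxtimes\beta\ }
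\bigoplus_j D_j\boxtimes V_j\Bigr).
\]
By Lemma \ref{zigzag-lem} and \eqref{zigzag-eq}, the derived direct image of
$\cF\ot x$ on $X\times Y$ is $\cE$.

The Tor-amplitude of $C_j\boxtimes U_j[1]$ is contained in $[-t-1,-1]$, and that
of $D_j\boxtimes V_j$ in $[-t-2,-1]$. These intervals do not depend on $j$. So
$\cF$ is represented by a complex of vector bundles in degrees $-t-2,\ldots,-1$.
Since $x$ is exceptional, $\cB\boxtimes x$ is an admissible subcategory of
$D^b(Y\times Z)$ equivalent to $\cB$. It is locally split if $\cB$ is. By the
projection formula,
\[
\lan\cA,\cB\ran_\cE\simeq\lan\cA,\cB\boxtimes x\ran_\cF .
\]
Corollary \ref{short-cor}, with $a=t+1$, embeds this category into a host of
dimension $\dim X+\dim Y+t+12$.
\end{proof}

\subsection{Exceptional collections}

A \emph{block} of an exceptional collection is a set of consecutive, mutually
orthogonal members.

\begin{thm}\label{exc-thm}
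Let $\cS$ be a proper category with a full exceptional collection of length
$\ell\ge1$, divided into $b$ blocks. Then $\cS$ embeds into the derived category
of a host of dimension $12(\ell-1)$, and also into that of a host of dimension
$14b-12$.
\end{thm}

\begin{proof}
We prove both claims by induction, together with the statement that the image is
locally split. A single exceptional object is realized on a point, and a block
is realized by the line bundles $y_j$ on a surface. Now write
$\cS=\lan\cA,\cB\ran$, where $\cB$ is generated by the last object (resp., by the
objects $e_j$ of the last block). Embed $\cA$ into $D^b(X)$ by the inductive
hypothesis, and realize $\cB$ on a point (resp., on a surface) as just described.
Since $\cA$ is saturated, the functor $\Hom(-,e_j)$ on $\cA$ is represented by
an object $M_j\in\cA$. So $\cS\simeq\lan\cA,\cB\ran_\cE$ with
$\cE=\bigoplus_j M_j\boxtimes y_j^{-1}$. (For a single object the second factor
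is absent.) This complex is locally split. By Proposition \ref{glue-prop} the
dimension increases by $12$ (resp., by $14$), and the image is locally split.
\end{proof}

\section{Approximation by exceptional collections}\label{tower-sec}

\subsection{Faithful and separable functors}

For an object $G$ of a category, let $\lan G\ran_1$ consist of the summands of
finite direct sums of shifts of $G$. Let $\lan G\ran_{m+1}$ consist of the
summands of extensions of an object of $\lan G\ran_1$ by an object of
$\lan G\ran_m$. For a saturated category $\cT$, the number $\Rdim\cT$ is the
least $r\ge0$ such that $\cT=\lan G\ran_{r+1}$ for some $G$. The number
$\Ddim\cT$ is the least $d\ge0$ such that
\[
\id_\cT\in\lan\Hom(E,-)\ot G\ran_{d+1}\subset\Fun(\cT,\cT)
\]
for some objects $E$ and $G$. We will use the standard inequalities
\begin{equation}\label{std-eq}
\Rdim\cT\le\Ddim\cT,\qquad \Ddim D^b(X)\le2\dim X,\qquad \Ddim\cS\le\ell-1,
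\end{equation}
where $X$ is smooth and projective and $\cS$ has a full exceptional collection
of length $\ell$ (see \cite{Ro}, \cite{BF}, \cite{EL}).

A morphism is a \emph{$G$-ghost} if it induces zero on $H^*\Hom(G,-)$. The ghost
lemma says that a composition of $m$ such morphisms vanishes if its source lies
in $\lan G\ran_m$ (see \cite[Lem.\ 4.11]{Ro}).

Let $F:\cT\to\cS$ be a functor between saturated categories, with left adjoint
$L$ and counit $\epsilon:LF\to\id$. Since epimorphisms in a triangulated
category split, $F$ is faithful if and only if each $\epsilon_E:LFE\to E$ has a
section. It is separable if $\epsilon$ has a section in the homotopy category of
$\Fun(\cT,\cT)$. Fully faithful functors are separable, and both classes are
closed under composition.

\begin{lem}\label{mono-lem}
If $F$ is faithful, then $\Rdim\cT\le\Rdim\cS$. If $F$ is separable, then
$\Ddim\cT\le\Ddim\cS$.
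\end{lem}

\begin{proof}
If $\cS=\lan G\ran_m$ and $F$ is faithful, then every $E$ is a summand of
$LFE\in\lan LG\ran_m$. For the second claim, apply the exact functor
$\Phi\mapsto L\Phi F$. It takes $\id_\cS$ to $LF$, and $\Hom(E,-)\ot G$ to
$\Hom(LE,-)\ot LG$.
\end{proof}

\subsection{A tower of ghosts}

\begin{prop}\label{tower-prop}
Let $G$ be an object of a saturated category $\cT$. For every $m\ge0$ there are
a saturated category $\cS_m$ with a full exceptional collection of length $m+1$,
and a functor $L_m:\cS_m\to\cT$ with right adjoint $F_m$, having the following
property. Put $K_m=\Cone(L_mF_m\to\id)$. Then the canonical map $\id\to K_m$
factors as
\[
\id\to K_0\to K_1\to\cdots\to K_m,
\]
and each arrow becomes a $G$-ghost when evaluated on any object of $\cT$.
\end{prop}

\begin{proof}
Let $\cS_0=\Perf\k$ and $L_0(\k)=G$. Then $L_0F_0E=\Hom(G,E)\ot G$, so
$E\to K_0E$ is a $G$-ghost.

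Suppose that $(\cS,L,F)=(\cS_m,L_m,F_m)$ has been constructed. Let $s$ be the
image of $G$ under the \emph{left} adjoint of $L$, and let $u:G\to Ls$ be the
unit. Every morphism $G\to Ls'$ then has the form $L(f)\circ u$ for some
$f:s\to s'$. Let $\cS'=\lan z,\cS\ran$ be obtained by adjoining an exceptional
object $z$ with $\Hom(z,-)=\Hom(s,-)$ on $\cS$. In other words, we freely adjoin
an object $z$ and a morphism $\eta:z\to s$. Extend $L$ to $L':\cS'\to\cT$ by
$L'z=G$ and $L'\eta=u$. Let $F'$ be the right adjoint of $L'$, with counit
$\epsilon'$. Viewing $F$ as a functor to $\cS'$, we see that
$\epsilon:L'F\to\id$ is adjoint to a map $c:F\to F'$. Put $\gamma=L'c$. Then
$\epsilon'\gamma=\epsilon$, so $\gamma$ induces a map $K_m\to K_{m+1}$ under
$\id$, where we take $\cS_{m+1}=\cS'$.

Let $n:G\to LFE$ satisfy $\epsilon n=0$. We claim that $\gamma n=0$. Write
$n=L(f)\circ u$. Then $\gamma n=L'(g)$, where $g=c\,f\,\eta:z\to F'E$. The
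morphism adjoint to $g$ is
\[
\epsilon'\circ L'(g)=\epsilon'\gamma n=\epsilon n=0.
\]
Hence $g=0$, which proves the claim.

Now take a morphism $G\to K_mE$. Its boundary $G\to LFE[1]$ is killed by
$\epsilon$, and therefore by $\gamma$. So its image $G\to K_{m+1}E$ has zero
boundary and factors through $E\to K_{m+1}E$. The latter map factors through the
ghost $E\to K_0E$, so the image is zero. The same argument applies to all shifts
of $E$.
\end{proof}

\noindent{\it Proof of Theorem B.}
Let $r=\Rdim\cT$, and apply Proposition \ref{tower-prop} to an object $G$ with
$\cT=\lan G\ran_{r+1}$. By the ghost lemma, $E\to K_rE$ is zero for all $E$. So
$F_r:\cT\to\cS_r$ is faithful.

Let $d=\Ddim\cT$, and choose $P=\Hom(E,-)\ot G$ with $\id\in\lan P\ran_{d+1}$.
Apply Proposition \ref{tower-prop} to this $G$. By Yoneda's lemma,
$\Hom(P,\Phi)\simeq\Hom(G,\Phi E)$ for every $\Phi\in\Fun(\cT,\cT)$. Thus
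$\id\to K_d$ is a composition of $d+1$ morphisms which are $P$-ghosts, and it
vanishes. So $F_d:\cT\to\cS_d$ is separable.

Composing with the embeddings of Theorem \ref{exc-thm}, we get functors to
varieties of dimensions $12r$ and $12d$. All the lower bounds follow from Lemma
\ref{mono-lem} and \eqref{std-eq}.
\qed

\section{From separable functors to embeddings}\label{cell-sec}

\subsection{Attaching cells}

A functor $q:\cX\to\cB$ is a \emph{quotient functor} if it identifies $\cB$ with
the split closure of $\cX/\ker q$. Quotient functors are stable under
composition, and under tensoring with any category. For such a functor, every
morphism $qM\to qN$ is represented by a roof in $\cX$. Moreover, for every
$M\in\cB$ the object $M\oplus M[1]$ lies in the essential image of $q$ (see
\cite{Ne}, \cite{Th}). If $\cX$ and $\cB$ are saturated, then the right adjoint
of $q$ embeds $\cB$ into $\cX$.

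Fix a saturated category $\cS$. We say that $\cB$ has \emph{size at most $s$} if
there is a quotient functor $\cX\to\cB$, where $\cX$ is saturated and has a
semiorthogonal decomposition into at most $s$ copies of $\cS$. Note that $\cB$
need not be proper.

For a functor $m:\cS\to\cX$, let $\cX[m]=\lan\cS,\cX\ran$ be the category glued
along the bimodule $\Hom(m(-),-)$. A functor $\cX[m]\to\cC$ is the same as a
triple
\begin{equation}\label{univ-eq}
\phi:\cX\to\cC,\qquad h:\cS\to\cC,\qquad h\to\phi m.
\end{equation}

We identify $\cB$-bimodules with colimit-preserving endofunctors of the derived
category of $\cB$-modules. A functor $\phi:\cB\to\cC$ extends to modules, where
it has a colimit-preserving right adjoint $\phi^R$. For colimit-preserving
functors $\Phi$ and $\Psi$ there is a natural isomorphism
\begin{equation}\label{mate-eq}
\Hom(\Phi\phi^R,\Psi)\simeq\Hom(\Phi,\Psi\phi).
\end{equation}
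A \emph{cell} over $\cB$ is a bimodule of the form $gf^R$, where
$f,g:\cS\to\cB$. Shifts of cells are cells. A bimodule has \emph{length at most
$\ell$} if it is an iterated extension of $\ell$ cells. Passing to direct
summands is not allowed here. For $\phi:\cB\to\cC$, the operation
$P\mapsto\phi P\phi^R$ takes cells to cells, so it does not increase the length.

Given a map of bimodules $\theta:P\to\id_\cB$, we denote by $\cB/\theta$ a
category such that functors $\cB/\theta\to\cC$ are the same as pairs consisting
of a functor $\phi:\cB\to\cC$ and a null-homotopy of $\phi\theta:\phi P\to\phi$.
If $P=gf^R$ is a cell, then by \eqref{mate-eq} we can view $\theta$ as a map
$g\to f$, and the null-homotopy as one of $\phi g\to\phi f$. If $\theta=0$, then
passing to $\cB/\theta$ freely adjoins a map $\phi P[1]\to\phi$.

\begin{lem}\label{cell-lem}
Suppose that $\cB$ has size at most $s$, as witnessed by $q:\cX\to\cB$.

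\noindent
(i) The bimodule $\id_\cB$ has length at most $s$.

\noindent
(ii) Let $\theta:g\to f$ be a map of functors $\cS\to\cB$, both of which lift to
$\cX$. Then $\cB/\theta$ exists, and for some $m:\cS\to\cX$ there is a quotient
functor $\cX[m]\to\cB/\theta$ compatible with $q$.

\noindent
(iii) If $P$ has length at most $\ell$, then for every $\theta:P\to\id_\cB$ the
category $\cB/\theta$ exists and has size at most $s+5\ell$.
\end{lem}

\begin{proof}
(i) The identity of $\cX$ is an iterated extension of the projections
$\cX\to\cS\to\cX$ onto its components. These are cells, since every functor
$\cX\to\cS$ has a left adjoint. It remains to note that $qq^R\simeq\id_\cB$.

(ii) The functor $\Fun(\cS,\cX)\to\Fun(\cS,\cB)$ is a quotient functor. So,
after changing the lift of $g$, we can lift $\theta$ to
$\tilde\theta:\tilde g\to\tilde f$. Let $m$ be the fibre of $\tilde\theta$. By
\eqref{univ-eq}, a functor out of $\cX[m]$ consists of functors $\phi$ and $h$,
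a map $\sigma:h\to\phi\tilde g$, and a null-homotopy of
$\phi\tilde\theta\circ\sigma$. Take the quotient of $\cX[m]$ by $\ker q$ and by
the cones of the components of the universal $\sigma$. A functor out of this
quotient is a set of data as above in which $\phi$ factors through $\cB$ and
$\sigma$ is invertible. This is the universal property of $\cB/\theta$.

(iii) We first show that any $f:\cS\to\cB$ can be made to lift by gluing two
more copies of $\cS$ to $\cX$ and extending $q$. Choose a lift $m$ of
$f\oplus f[1]$. The quotient of $\cX[m]$ by $\ker q$ is $\cB[f\oplus f[1]]$.
Inverting the first component of the universal map $h\to f\oplus f[1]$, we get a
quotient $\cB_1$ of $\cX[m]$. It is obtained from $\cB$ by freely adjoining a map
$\omega:f\to f[1]$, and the functor $f:\cS\to\cB_1$ lifts to $\cX[m]$, with lift
$h$. A map together with a null-homotopy of it is a contractible choice, so
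$\cB_1/\omega\simeq\cB$. Applying (ii) to $\omega$ gives the required extension
of $q$.

If $P=gf^R$ is a cell, we use this twice to lift $f$ and $g$, and then apply
(ii). This adds five copies of $\cS$. In general, take a triangle
$P'\to P\to P''$, where $P''$ is a cell and $P'$ has length at most $\ell-1$. By
induction we have $\psi:\cB\to\cB'=\cB/(\theta|_{P'})$. The universal
null-homotopy factors $\psi\theta$ through a map $\psi P''\to\psi$, which by
\eqref{mate-eq} corresponds to a map $\theta'':\psi P''\psi^R\to\id_{\cB'}$.
For any functor out of $\cB'$, extending the given null-homotopy from $P'$ to $P$
is the same as choosing a null-homotopy of the image of $\theta''$. Hence
$\cB/\theta=\cB'/\theta''$, and $\psi P''\psi^R$ is a cell.
\end{proof}

\subsection{A uniform bound}

\begin{thm}\label{bound-thm}
Let $F:\cT\to\cS$ be a separable functor between saturated categories. Suppose
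that $[\id_\cT]=[Q]$ in $K_0(\Fun(\cT,\cT))$ for some functor $Q$ that factors
through $\cS$. Then $\cT$ embeds into a saturated category having a
semiorthogonal decomposition into at most $63$ copies of $\cS$.
\end{thm}

\begin{proof}
It is enough to show that $\cT$ has size at most $63$. Let $L$ be the left
adjoint of $F$. By separability, $\id_\cT$ is the image of an idempotent
endomorphism $e$ of $LF$ in the homotopy category of $\Fun(\cT,\cT)$.

\smallskip\noindent
{\it Step 1. The bimodule $\id_\cT$ has length at most $9$.}
The cells over $\cT$ are exactly the endofunctors that factor through $\cS$. In
particular $Q$ is a cell. For any $U\in\Fun(\cT,\cT)$, the cone of $U(1-e)$ on
the cell $ULF$ is $U\oplus U[1]$. So $U\oplus U[1]$ has length at most $2$.

Since $[\id]=[Q]$, there are objects $U,V,W\in\Fun(\cT,\cT)$ and triangles
\[
U\to\id\oplus V\to W,\qquad U\to Q\oplus V\to W
\]
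(this is Landsburg's criterion for equality in $K_0$, see \cite{Th}). Add the
split triangle $U[1]\to U[1]\oplus W[1]\to W[1]$ to both, and put
$V'=V\oplus U[1]\oplus W[1]$. We see that $\id\oplus V'$ and $Q\oplus V'$ have
length at most $4$. Therefore $V'=\Cone(Q\to Q\oplus V')$ has length at most
$5$, and $\id=\Cone(V'\to\id\oplus V')$ has length at most $9$.

\smallskip\noindent
{\it Step 2. The category $\cT$ is a retract of a category $\cB$ of size at most
$3$.} For any functor $j:\cS\to\cC$, formula \eqref{mate-eq} gives
\begin{equation}\label{end-eq}
\Hom(jF,jF)\simeq\Hom(j,jFL),
\end{equation}
compatibly with functors out of $\cC$. Let $j:\cS\to\cB_1$ be obtained by freely
adjoining a map $j\to jFL$, and let $\tilde e$ be the corresponding endomorphism
of $jF$. By the universal property, $L$ extends to a functor $r_1:\cB_1\to\cT$
with $r_1\tilde e=e$. Let $\theta:j\to jFL$ correspond to $\tilde e^2-\tilde e$
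under \eqref{end-eq}, and put $\cB=\cB_1/\theta$. Applying Lemma
\ref{cell-lem}(ii) twice, we see that $\cB$ has size at most $3$.

Since $e^2=e$, the map $r_1\theta$ is null-homotopic. So $r_1$ extends to a
functor $r:\cB\to\cT$. The image of $\tilde e$ is an idempotent in the homotopy
category of $\Fun(\cT,\cB)$, which is split-closed. Let $i:\cT\to\cB$ be the
summand that it defines. Then $ri$ is the summand of $LF$ defined by $e$, so
$ri\simeq\id_\cT$.

\smallskip\noindent
{\it Step 3. The mapping torus.}
By Lemma \ref{cell-lem}(i), $\id_\cB$ has length at most $3$. Composing with
$ir$ on the left preserves cells, so the bimodule $ir$ also has length at most
$3$. By Lemma \ref{cell-lem}(iii), the category $\phi:\cB\to\cB'$ obtained by
freely adjoining a map $\nu:\phi\,ir\to\phi$ has size at most $3+15=18$. The same
is true of its quotient $\cB''$ in which $\nu$ is inverted.

For a category $\cC$, consider the space of quadruples
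\[
\phi:\cB\to\cC,\qquad\psi:\cT\to\cC,\qquad\phi i\simeq\psi,\qquad\psi r\simeq\phi.
\]
Eliminating $\psi$ identifies it with the space of pairs
$(\phi,\ \phi\,ir\simeq\phi)$, that is, with the space of functors
$\cB''\to\cC$. Eliminating $\phi$ and using $ri\simeq\id$ identifies it with the
space of pairs $(\psi,t)$, where $t$ is an automorphism of $\psi$. So $\cB''$
carries a universal such pair, $\psi:\cT\to\cB''$ and $t:\psi\simeq\psi$.

By \eqref{mate-eq}, the endomorphism $t-1$ of $\psi$ corresponds to a map
$\theta':\psi\psi^R\to\id_{\cB''}$. A functor out of $\cB''/\theta'$ consists of
a functor out of $\cT$, an automorphism of it, and a path from this automorphism
to the identity. Hence $\cB''/\theta'\simeq\cT$. By Step 1, $\psi\psi^R$ has
length at most $9$. So by Lemma \ref{cell-lem}(iii), $\cT$ has size at most
$18+45=63$.
\end{proof}

\subsection{Proof of Theorem A}

Put $d=\Ddim\cT$ and $n=\mdim\cT$. Suppose that $\cT$ embeds into $D^b(X)$. The
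embedding and its adjoint show that $n\le\dim X$, while Lemma \ref{mono-lem} and
\eqref{std-eq} give $d\le2\dim X$. This proves the lower bound.

For the upper bound we may assume that $n$ is finite. Choose a smooth projective
$Y$ of dimension $n$ and a functor $Q:\cT\to D^b(Y)\to\cT$ with $[Q]=[\id]$. By
Theorem B there is a separable functor $F_d:\cT\to\cS_d$, where $\cS_d$ has a
full exceptional collection of length $d+1$. Put
\[
\cS=\cS_d\times D^b(Y).
\]
The functor $(F_d,0):\cT\to\cS$ is separable, and $Q$ factors through $\cS$. By
Theorem \ref{bound-thm}, $\cT$ embeds into a saturated category $\cX$ with a
semiorthogonal decomposition into at most $63$ copies of $\cS$.

If $n=0$, then $Y$ is a finite set of points, and $\cS$ has a full exceptional
collection with $d+1$ blocks. So $\cX$ has one with at most $63(d+1)$ blocks. By
Theorem \ref{exc-thm}, $\cX$ embeds into a host of dimension at most
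$14\cdot63(d+1)=882(d+1)$.

In general, embed $Y$ into $\P^{2n+2}$. The blow-up of $\P^{2n+2}$ along $Y$ is
a host whose derived category contains $D^b(Y)$ by \cite{O1}. By Theorem
\ref{exc-thm}, $\cS_d$ embeds into a host of dimension $12d$. Proposition
\ref{glue-prop}, with $\cE=0$, then embeds $\cS$ into a host of dimension
$m_0=12d+2n+14$. Define $m_{j+1}=4m_j+12$. A saturated category glued from at
most $2^j$ copies of $\cS$ embeds into a host of dimension at most $m_j$. This
follows by induction on $j$: divide the components into two halves and apply
Proposition \ref{glue-prop}. Hence $\cX$, and with it $\cT$, embeds into a host
of dimension at most
\[
m_6=4^6(12d+2n+18)-4<10^5(d+n+1).\qquad\square
\]

\section{Partially wrapped Fukaya categories}\label{Fuk-sec}

\subsection{Colimits of quiver categories}

The following argument is the one used by Bai and C\^ot\'e \cite{BC} to bound the
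Rouquier dimension of a colimit. We combine it with Theorem \ref{exc-thm}. The
\emph{height} of an element $p$ of a finite poset is the largest $h$ for which
there is a chain $p_0<\cdots<p_h=p$.

\begin{prop}\label{colim-prop}
Let $\cW$ be the colimit of a diagram of proper categories $\cC_p$ indexed by a
finite poset. Suppose that each $\cC_p$ has a full exceptional collection with
at most $b_h\ge1$ blocks, where $h$ is the height of $p$. Put $b=\sum_h b_h$. Then
there is a quotient functor $D^b(X)\to\cW$, where $X$ is a host of dimension at
most $14b-12$. If $\cW$ is proper, then it embeds into $D^b(X)$ as an admissible
subcategory.
\end{prop}

\begin{proof}
Let $F_{pq}:\cC_p\to\cC_q$ be the transition functors, and let $\cX$ be the
category generated by the Grothendieck construction of the diagram. Thus $\cX$
is generated by the $\cC_p$, and for $M\in\cC_p$, $N\in\cC_q$ the complex
$\Hom_\cX(M,N)$ is $\Hom(F_{pq}M,N)$ if $p\le q$, and zero otherwise. The colimit
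$\cW$ is the quotient of $\cX$ by the cones of the canonical maps $M\to F_{pq}M$
(see \cite{GPS1}).

Distinct elements of the same height are incomparable, so the corresponding
subcategories of $\cX$ are mutually orthogonal. Ordering by height, we get a
full exceptional collection of $\cX$ with at most $b$ blocks. Theorem
\ref{exc-thm} embeds $\cX$ into $D^b(X)$ with $\dim X\le14b-12$. An adjoint of
this embedding is a quotient functor, and we compose it with $\cX\to\cW$. A
quotient of a smooth category is smooth. So if $\cW$ is proper, then it is
saturated, and the right adjoint of the quotient functor is the required
embedding.
\end{proof}

\subsection{Proof of Theorem C}

(i) By \cite[Sec.\ 3.6]{HKK}, $\cW$ is the category of global sections of a
constructible cosheaf on a finite ribbon graph. Its value on an edge is
$\Perf\k$, and its value on a vertex is the derived category of a quiver of type
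$A$. After subdividing the loops of the graph, this presents $\cW$ as a colimit
over a poset in which the edges have height $0$ and the vertices have height
$1$. By reflection functors, a quiver whose underlying graph is a tree is derived
equivalent to one in which every vertex is a source or a sink. Its derived
category therefore has a full exceptional collection with at most two blocks.
Proposition \ref{colim-prop} applies with $b=1+2$, and gives $\dim X\le30$.

(ii) We use the following description of $\cW$, which is derived in \cite{BC}
from the arborealization theorem \cite{AGEN} and the comparison with microlocal
sheaves \cite{GPS2}. The wrapped Fukaya category of a polarized Weinstein
manifold of dimension $2n$ is the colimit of a diagram indexed by the faces of a
finite simplicial complex of dimension at most $n$, and the values of the diagram
are derived categories of quivers whose underlying graphs are trees. So
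Proposition \ref{colim-prop} applies with $b\le2(n+1)$, and gives
$\dim X\le28n+16$.
\qed

\begin{example}
Let $\cC$ be one of the nodal stacky curves $R(r_1,\ldots,r_m;k_1,\ldots,k_m)$
of \cite{LP}. By \cite[Thm.\ A]{LP}, the derived category of its Auslander order
is a proper partially wrapped Fukaya category. It has a full exceptional
collection of length $3(r_1+\cdots+r_m)$, and the genus of the surface can be
arbitrarily large. By Theorem C, it is an admissible subcategory of $D^b(X)$ for
a smooth projective rational variety $X$ of dimension at most $30$. It is also
shown in \cite{LP} that this category contains $\Perf(\cC)$ and has
$D^b(\operatorname{Coh}\cC)$ as a quotient. Hence the same is true of $D^b(X)$.
By \cite[Thm.\ B]{LP}, these two categories are the compact and the wrapped
Fukaya categories of the mirror surface.
\end{example}

\end{document}
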